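# The query complexity of equivalence testing with conditional samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that testing whether two unknown distributions on $[n]$ are equal or $\varepsilon$-far takes
$$\Theta\!\left(\frac{\log\log n}{\varepsilon}+\frac1{\varepsilon^2}\right)$$
adaptive conditional samples. This determines the complexity up to an absolute constant factor. For fixed $\varepsilon$ and $k\le\log\log n$ rounds of queries, we show that the complexity is $k(\log n)^{\Theta(1/k)}$. We also give nearly tight bounds for distance estimation, tolerant identity testing and histogram learning. The algorithms rest on an exact formula for the probability of an element. The main lower bound simulates each conditional query by a single comparison in one of many independent binary searches.

## 1. Introduction

A *conditional query* to a distribution $p$ on $[n]$ specifies a nonempty set $S$ and receives an independent sample from $p$ conditioned on $S$ [CFGM, CRS]. If $p(S)=0$, the answer is uniform on $S$; none of the algorithms we construct makes such a query. Queries may be adaptive, and algorithms must succeed with probability $2/3$. Throughout, $n\ge4$ and $\log$ has base 2.

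In *equivalence testing*, both $p$ and $q$ are unknown, and we must distinguish $p=q$ from $d_{\rm TV}(p,q)\ge\varepsilon$. In *identity testing*, $p$ is known.

### Previous results

Canonne, Ron and Servedio [CRS] showed that identity testing has complexity independent of $n$. They also gave a $\mathrm{poly}(\log n,1/\varepsilon)$ equivalence tester and an $\Omega(\varepsilon^{-2})$ lower bound. Fischer asked for the complexity of equivalence testing (sublinear.info, Problem 66). Acharya, Canonne and Kamath [ACK] proved an $\Omega(\sqrt{\log\log n})$ lower bound, and Falahatgar et al. [FJOPS] gave an $\tilde O(\varepsilon^{-5}\log\log n)$ upper bound.

The best bounds to date, as tabulated in October 2026 in [Kam], are the following.

* The upper bound $(\varepsilon^{-1}\log\log n+\varepsilon^{-5})\,\mathrm{polylog}(1/\varepsilon)$ of Adar, Fischer and Levi [AFL].
* The lower bound $\log\log n/\mathrm{poly}(\log\log\log n)$ of Chakraborty, Chakraborty and Kumar [CCK], together with $\Omega(\varepsilon^{-2})$.

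The dependence on $\varepsilon$ is posed as an open problem in [CCK]. Narayanan [Nar] asked whether tolerant identity testing is possible with $\tilde O(\varepsilon^{-2})$ queries. Kamath [Kam] showed that non-adaptive equivalence testing takes $\tilde\Theta(\varepsilon^{-2}\log n)$ queries, and asked how many rounds of adaptivity are needed to reach $\tilde O(\log\log n)$. We answer all three questions.

### New results

**Theorem 1.** For $0<\varepsilon\le1/4$, equivalence testing has query complexity $\Theta(\varepsilon^{-1}\log\log n+\varepsilon^{-2})$, and identity testing has query complexity $\Theta(\varepsilon^{-2})$.

**Theorem 2.** Let $0\le\varepsilon_1<\varepsilon_2\le1$ and $\gamma=\varepsilon_2-\varepsilon_1$. Consider distinguishing $d_{\rm TV}(p,q)\le\varepsilon_1$ from $d_{\rm TV}(p,q)\ge\varepsilon_2$.

* (a) $O\big(\gamma^{-2}(\varepsilon_2\log\log n+\log^4(2/\gamma))\big)$ queries suffice. With $\varepsilon_2$ replaced by 1, this many suffice to estimate $d_{\rm TV}(p,q)$ within $\pm\gamma$.
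* (b) If $p$ is known, both tasks take $O(\gamma^{-2}\log^4(2/\gamma))$ queries.
* (c) Let $\varepsilon_2\le1/4$. Then $\Omega(\gamma^{-2})$ queries are necessary, even for known $p$. If both distributions are unknown and $\gamma\ge(\log n)^{-1/15}$, then $\Omega(\gamma^{-2}\varepsilon_2\log\log n)$ are necessary.

When $\gamma<(\log n)^{-1/15}$, we have $\log\log n=O(\log(1/\gamma))$. So for $\varepsilon_2\le 1/4$, the bounds always match up to $\mathrm{polylog}(1/\gamma)$.

A *$k$-round* algorithm submits its queries in $k$ batches, each chosen after seeing the answers to earlier batches.

**Theorem 3.** Fix $0<\varepsilon\le1/4$. There are $c,C>0$ such that, for $1\le k\le\log\log n$, the $k$-round complexity of equivalence testing lies between $ck(\log n)^{c/k}$ and $Ck(\log n)^{C/k}$.

Thus $O(\log\log n)$ queries require $\Omega(\log\log n)$ rounds. For $\tilde O(\log\log n)$ queries, $\Theta(\log\log n/\log\log\log\log n)$ rounds are necessary and sufficient.

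Write $p^\downarrow$ for $p$ sorted in decreasing order. *Histogram learning* asks for a distribution $p'$ with $d_{\rm TV}(p^\downarrow,p'^\downarrow)\le\varepsilon$.

**Theorem 4.** Histogram learning, and hence testing any label-invariant property, takes $\tilde O(\varepsilon^{-3}\log n)$ queries. For large $n$ and $n^{-1/2}\le\varepsilon\le1/66$, histogram learning requires $\Omega(\varepsilon^{-3}\log n)$ queries.

In the table, a star hides factors of $\mathrm{polylog}(1/\varepsilon)$.

| Task | Previous upper bound | Previous lower bound | This paper |
|---|---|---|---|
| Equivalence | $O^*(\frac{\log\log n}{\varepsilon}+\frac1{\varepsilon^5})$ [AFL] | $\tilde\Omega(\log\log n)+\Omega(\frac1{\varepsilon^2})$ [CCK, CRS] | $\Theta(\frac{\log\log n}{\varepsilon}+\frac1{\varepsilon^2})$ |
| Identity | $O^*(\varepsilon^{-2})$ [FJOPS] | $\Omega(\varepsilon^{-2})$ [CRS] | $\Theta(\varepsilon^{-2})$ |
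| Distance, both unknown | $O^*(\frac{\log\log n}{\varepsilon^2}+\frac1{\varepsilon^7})$ [AFL] | as for equivalence | $\Theta^*(\frac{\log\log n}{\varepsilon^2})$ |
| Distance, one known | $O^*(\varepsilon^{-4})$ [Nar] | $\Omega(\varepsilon^{-2})$ [CRS] | $\Theta^*(\varepsilon^{-2})$ |
| Histogram | $\tilde O(\varepsilon^{-7}\log n)$ [AFL] | $\Omega(\varepsilon^{-1}\log n)$ [AFL] | $\tilde\Theta(\varepsilon^{-3}\log n)$ |

We do not determine the logarithmic factors in Theorems 2 and 4, or the constant in the exponent in Theorem 3.

### Ideas and credit

The algorithms use the identity
$$p(x)=\frac{\Pr[\,x\text{ wins a pair query against a sample from }p\,]}{\mathbb E[\,\text{position of }x\text{ when sampling from }p\text{ without replacement}\,]}.$$
After subsampling the domain at the right rate, the denominator has an unbiased estimator of constant expected cost and constant relative variance.

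Comparing $x$ with a random set whose density is found by binary search is the approach of [FJOPS, AFL], and [AFL] use noisy binary search for it. Our schedule of accuracies in Section 3 comes from [FJOPS]. Sections 5 and 6 use multilevel Monte Carlo [Gil]; a related multiscale scheme appears in [Nar].

The lower bound uses geometric weight classes of equal mass, as in [CRS, ACK]. Unlike the instances of [ACK, CCK], ours has no hidden support size. Instead, each sampled element hides its own scale, so a binary search must be paid for again and again. Replacing the oracle by a weaker one is an idea of [CCK], and [AFL] reduce a single binary search to mass estimation. To handle adaptivity we condition on auxiliary exponential times, a device from Bayesian nonparametrics [JLP].

## 2. Estimating the probability of an element

We use a standard fact. If elements have independent exponential clocks with rates proportional to $p$, then they ring in the order of sampling from $p$ without replacement.

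For $p(x)>0$, define
$$r(x)=1+\sum_{y\ne x}\frac{p(y)}{p(x)+p(y)}\in[1,n],\qquad g(x)=p(x)r(x).$$
For $p(x)=0$, put $r(x)=1$ and $g(x)=0$. We write $r_p,g_p$ when the distribution needs naming.

### Duels

A *duel* for $x$ draws $y\sim p$ and then queries $\{x,y\}$. The element $x$ *wins* if it is the answer. This happens with probability
$$p(x)+\sum_{y\ne x}p(y)\frac{p(x)}{p(x)+p(y)}=g(x).$$
For $t\ge1$, let $\Delta_t(x)=\min\{1,(t\,g(x))^{-1/2}\}$.

**Lemma 5.** For $x\sim p$, $u>0$ and $t\ge1$,
$$\Pr[g(x)\le u]\le2u,\qquad \mathbb E\Delta_t^2\le\frac{1+2\ln t}{t},\qquad \mathbb E\Delta_t\le\frac3{\sqrt t}.$$

*Proof.* If some element has $g\le u$, let $x^*$ be a heaviest one. It beats each $y$ with $p(y)\le p(x^*)$ with probability at least $1/2$. So these $y$ have total mass at most $2g(x^*)\le2u$, and they include all elements with $g\le u$.

It follows that $\Pr[\Delta_t\ge v]\le2/(tv^2)$. Integrating, and using the trivial bound for $v\le t^{-1/2}$, gives the other two claims. ∎

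### Races

Let $p(x)>0$ and $0<\alpha\le1$. A *race at rate $\alpha$* forms a set $S$ containing each $y\ne x$ independently with probability $\alpha$. It queries $S\cup\{x\}$, deletes the answer from $S$, and repeats until the answer is $x$. Let $Z$ be the number of deleted elements. The race uses $Z+1$ queries.

**Lemma 6.** With $\lambda=\alpha(r(x)-1)$,
$$\mathbb EZ=\lambda,\qquad \mathbb Ee^{Z/(4+4\lambda)}\le4,\qquad 1-\lambda\le\Pr[Z=0]\le\frac2{1+\lambda}.$$

*Proof.* Give $x$ a clock $T$ of rate 1, and give $y$ a clock of rate $u_y=p(y)/p(x)$. Then $Z$ counts the elements of $S$ that ring before $T$. Given $T$, it is a sum of independent indicators with total mean
$$\Lambda=\alpha\sum_{y\ne x}(1-e^{-Tu_y}).$$
Since $\mathbb E(1-e^{-Tu})=u/(1+u)$, we get $\mathbb EZ=\lambda$. Markov's inequality then gives $\Pr[Z=0]\ge1-\lambda$.

The inequalities $v/(1+v)\le1-e^{-v}\le\min(1,v)$ imply
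$$\min(T,1)\frac{u}{1+u}\le1-e^{-Tu}\le(1+T)\frac u{1+u}.$$
Hence $\min(T,1)\lambda\le\Lambda\le(1+T)\lambda$. For $s=1/(4+4\lambda)$ we have $(e^s-1)\lambda\le1/2$, so
$$\mathbb Ee^{sZ}\le\mathbb Ee^{(e^s-1)\Lambda}\le\mathbb Ee^{(1+T)/2}=2\sqrt e<4.$$
Finally, $\Pr[Z=0]\le\mathbb Ee^{-\Lambda}\le\mathbb Ee^{-\lambda T}+e^{-\lambda}\le2/(1+\lambda)$. ∎

### Finding the rate

We use noisy binary search [FRPU]. If each comparison errs with probability at most $1/4$ given the past, a number can be located among $m$ sorted thresholds with $O(\log((m+1)/\beta))$ comparisons and failure probability $\beta\le1/2$.

For completeness, the algorithm walks on a balanced search tree whose leaves are extended by long chains. It moves up if the number appears to lie outside the current interval, and to the indicated child otherwise. With constant-size majority votes, each move is correct with probability at least $2/3$, and Azuma's inequality gives the bound.

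**Lemma 7.** Let $p(x)>0$, $1\le A\le B$ and $\beta\le1/2$. With $O(\log\log(4B/A)+\log(1/\beta))$ queries, one can output $\alpha\in(0,1]$ with this guarantee: if $r(x)\in[A,B]$, then $1\le\alpha r(x)\le2^{18}$ with probability at least $1-\beta$.

*Proof.* To compare $r=r(x)$ with $R\ge1$, make the first query of a race at rate $1/R$. Declare "$r>R$" if the answer is not $x$. Here $\lambda\le r/R\le1+\lambda$. By Lemma 6, the comparison errs with probability at most $1/4$ unless $R\in(r/8,8r)$.

Use the thresholds $64^iA\le B$ with $i\ge0$. At most one of them lies in $(r/8,8r)$. Split them into three lists according to $i\bmod3$. Search each list with failure parameter $\beta/3$, returning the largest threshold found to be below $r$, or $A$ if there is none.

At least two lists have only reliable comparisons. So with probability at least $1-\beta$, two of the outputs lie in $[r/64^3,r]$. Let $1/\alpha$ be the median output. ∎

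### The estimator

**Proposition 8.** There is a procedure $\mathrm{Mass}_p(x,t,\beta)$, for $t\ge1$ and $\beta\le1/2$, that takes a range $[A,B]\subset[1,\infty)$ and makes
$$O\big(\log\log(4B/A)+t\log(1/\beta)\big)$$
queries. It returns $\hat p\in[0,1]$ such that, with probability at least $1-\beta$:

1. $\hat p\le p(x)$;
2. if $r(x)\in[A,B]$, then $\hat p\ge(1-\Delta_t(x))\,p(x)$.

The default range is $[1,n]$, which always contains $r(x)$.

*Proof.* Put $\delta=1/(10\sqrt t)$ and $N=\lceil C\delta^{-2}\log(1/\beta)\rceil$, for a large constant $C$. The procedure is:

* Run $N$ duels and let $\bar g$ be the fraction won. Put $g^-=(\sqrt{\bar g}-\delta)_+^2$. If $g^-=0$, return 0. Otherwise we know $p(x)>0$.
* Find $\alpha$ by Lemma 7, with failure parameter $\beta/3$.
* Run $N$ races at rate $\alpha$. If they need more than $2^{20}N$ queries, stop and return 0.
* Let $\bar Z$ be their mean. Put $\lambda^+=(\bar Z+\delta)/(1-\delta)$ and $r^+=1+\lambda^+/\alpha$. Return $g^-/r^+$.

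The query bound is immediate, and the output is exact if $p(x)=0$. Otherwise, imagine all steps run to completion. Each of the following fails with probability at most $\beta/3$:
$$|\sqrt{\bar g}-\sqrt g|\le\delta,\qquad |\bar Z-\lambda|\le\delta(1+\lambda).$$
The first is the Chernoff bound, since the binary relative entropy satisfies $\mathrm{kl}(a\|b)\ge(\sqrt a-\sqrt b)^2$. The second is Bernstein's inequality for subexponential variables, using Lemma 6. It holds for every $\alpha$.

On these events,
$$(1-4\delta/\sqrt g)\,g\le g^-\le g,\qquad \lambda\le\lambda^+\le\lambda+\frac{2\delta(1+\lambda)}{1-\delta}.$$
Thus $r^+\ge r$, which gives claim 1.

Suppose also that $1\le\alpha r\le2^{18}$. Then $1+\lambda\le2\alpha r$. So the races use at most $(1+\delta)2^{19}N$ queries, and $r^+\le(1+5\delta)r$. Therefore $\hat p\ge(1-9\delta/\sqrt g)\,p(x)$. Together with $\hat p\ge0$, this gives claim 2. ∎

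Take $t=2/(c\varepsilon^2)$ and apply Lemma 5. For all $x$ outside a set of mass at most $c$, we obtain a $(1\pm\varepsilon)$-estimate of $p(x)$ from $O(\log\log n+1/(c\varepsilon^2))$ queries. The bound in [AFL] is $O(\log\log n)+\tilde O(1/(c\varepsilon^2)+1/\varepsilon^5)$.

## 3. The upper bounds in Theorem 1

Let $D(x)=(1-q(x)/p(x))_+$, so that $\mathbb E_{x\sim p}D(x)=d_{\rm TV}(p,q)$.

**The tester.** Put $m=\lceil4/\varepsilon\rceil$. For $j=1,\dots,m$, set $\delta_j=j/m$ and $\beta_j=1/(200j^2)$, and do the following.

1. Draw $x_j\sim p$.
2. Run duels under $p$ until $x_j$ has won $w_j=\lceil6\ln(1/\beta_j)\rceil$ times. Let $H_j$ be $2/w_j$ times the number of duels.
3. With $t_j=16H_j/\delta_j^2$, compute $\hat p=\mathrm{Mass}_p(x_j,t_j,\beta_j)$ and $\hat q=\mathrm{Mass}_q(x_j,t_j,\beta_j)$.
4. Reject if $\hat q<(1-\delta_j/2)\hat p$.

Accept if no iteration rejects.

**Correctness.** Given $x_j$, we have $\mathbb EH_j=2/g_p(x_j)$. A Chernoff bound gives $\Pr[H_j<1/g_p(x_j)]\le e^{-w_j/6}\le\beta_j$. So, except with probability $3\sum_j\beta_j<0.03$, every call to Mass succeeds and $\Delta_{t_j}(x_j)\le\delta_j/4$ under $p$ for every $j$. Assume this.

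If $p=q$, then $\hat q\ge(1-\delta_j/4)p(x_j)\ge(1-\delta_j/4)\hat p$ in every iteration. The tester accepts.

If $d_{\rm TV}(p,q)\ge\varepsilon$, then
$$\sum_{j=1}^m\Pr[D(x_j)\ge j/m]=\mathbb E\lfloor mD\rfloor\ge m\varepsilon-1\ge3.$$
By independence, some $j$ has $D(x_j)\ge\delta_j$, except with probability $e^{-3}<0.05$. That iteration rejects, because
$$\hat q\le(1-\delta_j)p(x_j)<(1-\delta_j/2)(1-\delta_j/4)p(x_j)\le(1-\delta_j/2)\hat p.$$

**Cost.** Iteration $j$ costs $O(\log\log n+H_j\delta_j^{-2}\log(1/\beta_j))$. Let $\mathcal G$ be the event that $g_p(x_j)>\beta_j$ for all $j$. By Lemma 5, it fails with probability at most $2\sum_j\beta_j<0.02$. Lemma 5 with $t=1/\beta_j$ also gives
$$\mathbb E\min\{1/\beta_j,\,1/g_p(x_j)\}\le1+2\ln(1/\beta_j).$$
Hence
$$\mathbb E[\text{cost}\cdot\mathbf 1_{\mathcal G}]=O\Big(m\log\log n+m^2\sum_{j\ge1}\frac{\log^2(j+1)}{j^2}\Big)=O\Big(\frac{\log\log n}\varepsilon+\frac1{\varepsilon^2}\Big).$$
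Stop the tester once it uses ten times this bound. By Markov's inequality, the total error probability is at most $0.03+0.05+0.02+0.1<1/3$.

**Identity testing.** If $p$ is known, simulate its oracle for free, and call $\mathrm{Mass}_q$ with $A=B=r_p(x_j)$. This range is valid when $q=p$. When $q\ne p$, the proof used only $\hat q\le q(x_j)$, which holds for any range. The cost becomes $O(\varepsilon^{-2})$. ∎

## 4. The lower bounds in Theorems 1–3

The bound $\Omega(\gamma^{-2})$ is the usual bound for estimating the bias of a coin. Take $p=(\frac12,\frac12)$ and $q=(\frac12+\varepsilon_i,\frac12-\varepsilon_i)$ for $i=1,2$. This also covers bounded $n$, so assume from now on that $n$ is large.

Put $K=\lfloor(\log n)^{1/3}\rfloor$, and define $M_k$ by
$$(1+2M_k/k)^k=\sqrt K,\qquad\text{that is,}\qquad M_k=\tfrac k2\big(K^{1/(2k)}-1\big).$$
Since $1+2M_k\le\sqrt K\le e^{2M_k}$, we have $\frac14\ln K\le M_k\le\sqrt K$ for all $k\ge1$.

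**Proposition 9.** Let $\varepsilon_2\le1/4$ and $\gamma=\varepsilon_2-\varepsilon_1\ge1/\log n$. Every $k$-round algorithm that distinguishes $d_{\rm TV}\le\varepsilon_1$ from $d_{\rm TV}\ge\varepsilon_2$ makes
$$\Omega\big(\min\{\sqrt K,\ M_k\varepsilon_2/\gamma^2\}\big)$$
queries.

This implies the remaining lower bounds. Note that $M_k=\Omega(\log\log n)$ for every $k$, so fully adaptive algorithms are covered.

* For Theorem 1, the term $\varepsilon^{-2}$ dominates when $1/\varepsilon\ge\log\log n$. Otherwise $\varepsilon^{-1}\log\log n\le(\log\log n)^2\le\sqrt K$, and we take $\varepsilon_1=0$, $\varepsilon_2=\varepsilon$.
* For Theorem 2(c), the assumption on $\gamma$ gives $\gamma^{-2}\log\log n\le\sqrt K$.
* For Theorem 3, $M_k=\Omega(k(\log n)^{1/(7k)})$ when $k\le\log\log n$.

We prove Proposition 9 by reduction from a game.

### 4.1 The box game

There are $Q$ boxes. Box $j$ holds a uniform position $f_j\in[K]$ and a bit $\xi_j\sim\mathrm{Bernoulli}(\eta)$, all independent. A *probe* $(j,v)$ reveals whether $f_j<v$, $f_j=v$ or $f_j>v$. If $f_j=v$, the box *opens* and $\xi_j$ is revealed. A player makes at most $Q$ probes in $k$ rounds, and does not know $\eta$.

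**Lemma 10.** For $0\le\eta_1<\eta_2<1$, a player's acceptance probabilities under $\eta_1$ and $\eta_2$ differ by at most
$$\sqrt{\frac Q{M_k}\cdot\frac{(\eta_2-\eta_1)^2}{\eta_2(1-\eta_2)}}.$$

*Proof.* Fix $j$, and fix all randomness except $f_j$. The player becomes a decision tree of depth $k$. A node that makes $m$ probes to box $j$ has at most $2m+1$ children.

Consider a leaf whose path makes $m_1+\dots+m_k\le M_k$ probes to box $j$. A uniformly random descent reaches it with probability at least
$$\prod_i(2m_i+1)^{-1}\ge(1+2M_k/k)^{-k}=K^{-1/2},$$
by the AM–GM inequality. So there are at most $\sqrt K$ such leaves. A leaf at which box $j$ is open determines $f_j$. Hence the probability that box $j$ opens and receives at most $M_k$ probes is at most $K^{-1/2}$.

At most $Q/M_k$ boxes receive more than $M_k$ probes. So the number $N$ of opened boxes satisfies
$$\mathbb EN\le Q/\sqrt K+Q/M_k\le2Q/M_k.$$

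Given its coins and all positions, the player is a decision tree that reads $N$ of the independent bits. By the chain rule, the relative entropy between the two experiments is at most $\mathbb E_{\eta_1}[N]\cdot\mathrm{kl}(\eta_1\|\eta_2)$. Now apply $\mathrm{kl}(\eta_1\|\eta_2)\le(\eta_2-\eta_1)^2/(\eta_2(1-\eta_2))$ and Pinsker's inequality. ∎

### 4.2 The hard instances

Let $L=K^2$. For large $n$, we have $L\ge16$ and $L^L\le\sqrt n$. Define a law $\nu$ by
$$\nu(1)=1-\eta,\qquad \nu(1/4)=\nu(7/4)=\eta/2.$$
It has mean 1. Each element of $[n]$ independently receives a *type*, which fixes two weights $w_p,w_q$.

* For a *level* $\ell\in[L]$ and $b\in\{1/4,1,7/4\}$, the type $(\ell,b)$ has probability $\pi(\ell,b)=\frac4L L^{-\ell}\nu(b)$. Its weights are $w_p=L^\ell$ and $w_q=bL^\ell$.
* The type *dust* has the remaining probability $\pi_0\ge1-8/L^2$. Its weights are $w_p=w_q=1$.

Let $p$ and $q$ be the normalized weight vectors. Call this random instance $\mathcal I_\eta$. Divide the levels into $K$ *blocks* of $K$ consecutive levels.

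We have $\mathbb Ew_p=\mathbb Ew_q=\mu:=4+\pi_0$ and $\mathbb E|w_p-w_q|=3\eta$. Each of these three variables lies in $[0,2\sqrt n]$ and has mean at most 5, so its variance is at most $10\sqrt n$. By Chebyshev's inequality, with probability $1-o(1)$,
$$d_{\rm TV}(p,q)=\frac{3\eta}{2\mu}\pm O(n^{-1/5}).\tag{1}$$
If $\eta=0$, then $p=q$ always.

### 4.3 Simulating conditional queries

**Lemma 11.** For every $k$-round algorithm making $Q\le K$ conditional queries, there is a $k$-round box player with the following property. For every $\eta$, its acceptance probability is within $O(Q^2/K)$ of the algorithm's acceptance probability on $\mathcal I_\eta$.

*Proof.* We may fix the algorithm's coins. We describe the true oracle by clocks, replace its two steps by ideal versions, and then implement the ideal process with boxes.

**The true process.** Initially every element is *fresh*. Process the queries one at a time. For a query $S$ to $s\in\{p,q\}$, let $U$ be the set of fresh elements of $S$, and let $V=S\setminus U$.

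* *Step 1.* If $U=\emptyset$, put $\tau=\infty$. Otherwise, give each $y\in U$ a new exponential clock of rate $w_s(y)$. Let $z$ ring first, at time $\tau$. Record $z$, $\tau$ and the type of $z$. From now on $z$ is *exposed* rather than fresh.
* *Step 2.* Give each $y\in V$ a new clock of rate $w_s(y)$. If any rings before $\tau$, answer with the first to ring. Otherwise answer $z$.

This is exactly the conditional oracle. The *history* consists of all records and answers. The algorithm sees only the answers.

**The posterior is a product measure.** For fresh $y$, let $a_s(y)$ be the sum of the times $\tau$ over earlier queries to $s$ that contained $y$. Given all types, Step 1 produces $(z,\tau)$ with density
$$w_s(z)\prod_{y\in U}e^{-\tau w_s(y)}.$$
Step 2 involves only exposed types. So, given the history, the fresh types are independent, and $y$ has type $\theta$ with probability proportional to
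$$\pi(\theta)\exp\big(-a_p(y)w_p(\theta)-a_q(y)w_q(\theta)\big).$$

During the next Step 1, conditioning on no ring before time $\tau$ simply adds $\tau$ to $a_s(y)$ for each $y\in U$. Write $a_p,a_q$ for these updated values. At time $\tau$, the event "$y$ rings and has type $\theta$" therefore occurs at rate
$$h_{y,\theta}(\tau)=\frac{\pi(\theta)w_s(\theta)\psi(\theta)}{\sum_{\theta'}\pi(\theta')\psi(\theta')},\qquad \psi(\theta)=e^{-a_p(w_p(\theta)-1)-a_q(w_q(\theta)-1)}.$$

**Ideal Step 1.** Put $a=a_p+a_q$. Call a block *live* for $y$ at time $\tau$ if $aL^\ell\le1$ for all of its levels $\ell$. Define two probability laws by $\nu_p(b)=\nu(b)$ and $\nu_q(b)=b\nu(b)$. The ideal step uses the rates
$$\tilde h_{y,\rm dust}=1,\qquad \tilde h_{y,(\ell,b)}=\frac4L\,\nu_s(b)\,\mathbf 1[\ell\text{ lies in a live block}].$$
We claim that, for every history, every $y\in U$ and every $\tau$,
$$\sum_\theta|h_{y,\theta}-\tilde h_{y,\theta}|=O(1/K).\tag{2}$$

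The denominator of $h$ lies in $[\pi_0,1]$, and the numerators sum to at most 5. So, at a total cost of $O(L^{-2})$, we may replace the denominator by 1 and the dust numerator $\pi_0$ by 1.

The numerator for $(\ell,b)$ is $\frac4L\nu_s(b)\psi(\ell,b)$. Both $w_p-1$ and $w_q-1$ lie in $[L^\ell/8,\,2L^\ell]$. Hence
$$0\le1-\psi(\ell,b)\le2aL^\ell,\qquad \psi(\ell,b)\le\frac8{aL^\ell}.$$
Use the first bound when $aL^\ell\le1$ and the second otherwise. Summing two geometric series gives
$$\sum_\ell\max_b\big|\psi(\ell,b)-\mathbf 1[aL^\ell\le1]\big|=O(1).$$
Fewer than $K$ levels with $aL^\ell\le1$ lie outside live blocks. The total error is therefore $O(K/L)=O(1/K)$, proving (2).

We now compare the laws of the true and ideal records. Index the pairs $(y,\theta)$ by $i$. Rates $h_i$ produce the record $(i,\tau)$ with density $h_i(\tau)\exp(-\int_0^\tau\sum_jh_j)$. Let $H=\sum_i\max(h_i,\tilde h_i)$. Both densities are at least
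$$\min(h_i,\tilde h_i)(\tau)\,\exp\Big(-\int_0^\tau H\Big).$$
The dust rates give $H\ge|U|$. So (2) implies $\sum_i\min(h_i,\tilde h_i)\ge(1-O(1/K))H$. Also $\int_0^\infty H(\tau)e^{-\int_0^\tau H}d\tau=1$. Hence the two records are within $O(1/K)$ in total variation.

**Ideal Step 2.** If $V$ is empty or contains only dust, use the true step. Otherwise, let $x$ be a non-dust element of $V$ in the highest block, breaking ties by label, and let $\ell$ be its level. Let $\ell^*$ be a nearest integer to $\log_L(1/\tau)$, with $\ell^*=-\infty$ if $\tau=\infty$.

* If $\ell>\ell^*$, answer $x$.
* If $\ell<\ell^*$, answer $z$.
* If $\ell=\ell^*$, answer $x$ with probability $1-e^{-\tau w_s(x)}$, and $z$ otherwise.

Say that a *collision* has occurred if two exposed non-dust elements lie in the same block. Suppose there has been none. Then every other element of $V$ has weight at most $7w_s(x)/L$. So in the true step, $x$ rings first within $V$, except with probability at most $7Q/L\le7/K$.

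The clock of $x$ rings before $\tau$ with probability $1-e^{-\tau w_s(x)}$. If $\ell>\ell^*$, then $\tau w_s(x)\ge K/4$. If $\ell<\ell^*$, then $\tau w_s(x)\le2/K$. Thus the true and ideal answers are within $O(1/K)$ in total variation.

**Coupling.** In the ideal Step 1, each fresh element has dust rate 1, and rate at most $4/K$ for each block. So the newly exposed element falls in any given block with probability at most $4/K$, whatever the history. The ideal process therefore has a collision with probability at most $2Q^2/K$.

Couple the two processes step by step, for as long as their histories agree and have no collision. Each query adds $O(1/K)$ to the probability of disagreement. Hence the full histories are within $O(Q^2/K)$ in total variation.

**Implementation with boxes.** In the ideal Step 1, the player samples only $z$, $\tau$, and the block of $z$ or the fact that $z$ is dust. The rates for this are 1 for dust and $4/K$ for each live block. They depend only on the queries and the times $\tau$, so the player needs no probes and no knowledge of $\eta$.

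Given these data, a non-dust $z$ has a uniform position in its block and an independent $b\sim\nu_s$. Under both $\nu_p$ and $\nu_q$, we have $\Pr[b\ne1]=\eta$, and the law of $b$ given $b\ne1$ does not depend on $\eta$. So, for the element exposed at query $j$, let box $j$ supply the position $f_j$ and the indicator $\xi_j=\mathbf 1[b\ne1]$. The player's own coins decide between $1/4$ and $7/4$.

In the ideal Step 2, the player knows $x$ and $\ell^*$. At most one probe compares $\ell$ with $\ell^*$. If they are equal, the box opens and the player learns $w_s(x)$. So the player simulates the ideal process exactly.

Finally, the choice of probe depends only on the queries so far and the player's coins. All probes for a batch of queries can therefore be made in one round. ∎

### 4.4 Proof of Proposition 9

Take
$$\eta_1=\frac{2\mu}3\Big(\varepsilon_1-\frac\gamma{20}\Big)_+,\qquad \eta_2=\frac{2\mu}3\Big(\varepsilon_2+\frac\gamma{20}\Big)\le\frac78.$$
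By (1), with probability $1-o(1)$ the instance $\mathcal I_{\eta_1}$ has distance at most $\varepsilon_1$ and $\mathcal I_{\eta_2}$ has distance at least $\varepsilon_2$. (If $\eta_1=0$, the first distance is exactly zero.) Also $(\eta_2-\eta_1)^2/(\eta_2(1-\eta_2))=O(\gamma^2/\varepsilon_2)$.

For a correct algorithm with $Q\le K$ queries, Lemmas 10 and 11 give
$$\frac13-o(1)\le O\Big(\frac{Q^2}K\Big)+O\Big(\sqrt{\frac{Q\gamma^2}{M_k\varepsilon_2}}\Big).$$
One of the two terms must be $\Omega(1)$, which proves the proposition. ∎

## 5. The upper bounds in Theorems 2 and 3

### One sample

Let $t\ge2$. Given $x$, compute $\hat p=\mathrm{Mass}_p(x,t,1/t)$ and $\hat q=\mathrm{Mass}_q(x,t,1/t)$. Put $Y_t(x)=(1-\hat q/\hat p)_+$, with $Y_t(x)=0$ if $\hat p=0$. This costs $O(\log\log n+t\log t)$ queries. We claim that
$$\mathbb E_{x\sim p}\big(Y_t(x)-D(x)\big)^2=O\Big(\frac{\log t}t\Big).\tag{3}$$

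Failed calls contribute at most $2/t$. Let $\omega=1-D(x)=\min(1,q(x)/p(x))$. Let $\Delta^p,\Delta^q$ be the values of $\Delta_t(x)$ for $p$ and $q$. When both calls succeed,
$$\omega(1-\Delta^q)\le1-Y_t\le\omega+2\Delta^p.$$
The upper bound is trivial if $\Delta^p\ge1/2$, and otherwise follows from $1-Y_t\le\omega/(1-\Delta^p)$. Thus
$$(Y_t-D)^2\le4(\Delta^p)^2+\omega(\Delta^q)^2.$$
Since $p(x)\omega\le q(x)$, applying Lemma 5 to both $p$ and $q$ proves (3).

If $p$ is known, use $\hat p=p(x)$, and call $\mathrm{Mass}_q$ with
$$A=\max\{1,\ 1/(t^2p(x))\},\qquad B=t/p(x).$$
Then $B/A\le t^3$, so the cost is $O(t\log t)$. To see that (3) still holds, consider the cases where the range is wrong.

* If $r_q(x)>B$, then $q(x)\le p(x)/t$. A successful call gives $|Y_t-D|\le1/t$.
* If $r_q(x)<A$ and $g_q(x)\le1/t$, then $\Delta^q=1$. The argument above applies unchanged.
* If $r_q(x)<A$ and $g_q(x)>1/t$, then $q(x)>tp(x)$. Such $x$ have total $p$-mass at most $1/t$.

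### Proof of Theorem 2(a) and (b)

Let $d=d_{\rm TV}(p,q)$ and $G=\log(2/\gamma)$. Put $t_0=2G^2/\varepsilon_2$ and $t_i=2^it_0$. Let $T=t_I$ be the first term that is at least $CG^2/\gamma^2$, for a large constant $C$.

Define $\hat d$ as the sum of these independent averages:

* the average of $T/t_0$ copies of $Y_{t_0}(x)$;
* for each $1\le i\le I$, the average of $T/t_i$ copies of $Y_{t_i}(x)-Y_{t_{i-1}}(x)$.

Each copy uses a new $x\sim p$, shared by its two terms.

The expectations telescope to $\mathbb EY_T$, so by (3) the squared bias is $O(\log T/T)$. Also by (3), each average with $i\ge1$ has variance $O(\log T/T)$. Since $\mathbb ED^2\le d$, the first average has variance at most $2dt_0/T+O(\log T/T)$. For large $C$, therefore,
$$\mathbb E(\hat d-d)^2\le\frac{2dt_0}T+O\Big(\frac{\log^2T}T\Big)\le\frac{\gamma^2}{24}\Big(1+\frac d{\varepsilon_2}\Big).$$

Compare $\hat d$ with $(\varepsilon_1+\varepsilon_2)/2$. Under either hypothesis, $d$ is at distance at least $\frac\gamma2\max(1,d/\varepsilon_2)$ from this threshold. So the error probability is at most $1/3$. With $\varepsilon_2=1$, the same inequality shows that $\hat d$ estimates $d$ within $\pm\gamma$.

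The total cost is $O((T/t_0)\log\log n+T\log^2T)$, and the $\log\log n$ factor is absent when $p$ is known. These are the stated bounds. ∎

### Proof of the upper bound in Theorem 3

For fixed $\varepsilon$, the tester just described, with $\varepsilon_1=0$, consists of $O(1)$ searches from Lemma 7 and $O(1)$ other queries. A search uses only whether each answer equals $x$. It is therefore a binary decision tree of depth $h=O(\log\log n)$.

Such a tree can be evaluated in $k'$ rounds. In each round, make the queries at all nodes in the next $\lceil h/k'\rceil$ levels. The whole tester then uses at most $C_0k'$ rounds, for a constant $C_0$, and $O(k'2^{h/k'})$ queries.

For $k\ge C_0$, take $k'=\lfloor k/C_0\rfloor$. For $k<C_0$, use the non-adaptive $\tilde O(\log n)$-query tester of [Kam]. ∎

## 6. Proof of Theorem 4

**Upper bound.** Let $N_p(v)=|\{x:p(x)>v\}|$. Then
$$\|p^\downarrow-p'^\downarrow\|_1=\int_0^1|N_p-N_{p'}|\,dv.$$
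Put $\phi_u=u^{-1}\mathbf 1_{[0,u)}$ and $\phi_0=0$, so that $N_p=\mathbb E_{x\sim p}\phi_{p(x)}$.

Use the Hilbert norm $\|f\|_*^2=\int_0^1f(v)^2v\,dv$. For $0\le u'\le u\le1$ with $u>0$, direct integration gives
$$\|\phi_u-\phi_{u'}\|_*^2\le1-u'/u,\qquad \|\phi_u-\phi_{u'}\|_1\le2(1-u'/u).$$
Let $F_t(x)=\phi_{\hat p}$, where $\hat p=\mathrm{Mass}_p(x,t,1/t)$. By Proposition 8 and Lemma 5, for $x\sim p$,
$$\mathbb E\|F_t-\phi_{p(x)}\|_*^2\le4/\sqrt t,\qquad \mathbb E\|F_t-\phi_{p(x)}\|_1\le8/\sqrt t.$$

Let $t_i=2^{i+1}$, let $T=t_I$ be the first term that is at least $C/\varepsilon^2$, and let $W=\ln(n/\varepsilon)$. Form the telescoping estimator $\hat N$ of Section 5 from the $F_{t_i}$, using $\lceil WT\log T/\sqrt{t_i}\,\rceil$ copies at level $i$. Its bias in $L^1$ is at most $8/\sqrt T$, and
$$\mathbb E\|\hat N-\mathbb E\hat N\|_*^2=O(1/(WT)).$$
By Cauchy–Schwarz, $\int_{\varepsilon/n}^1|f|\le\sqrt W\|f\|_*$. So for large $C$, we have $\int_{\varepsilon/n}^1|\hat N-N_p|\le\varepsilon/2$ with probability at least $2/3$.

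Output a distribution $p'$ minimizing $\int_{\varepsilon/n}^1|\hat N-N_{p'}|$. Since $|N_p-N_{p'}|\le n$ everywhere, the triangle inequality gives $\|p^\downarrow-p'^\downarrow\|_1\le2\varepsilon$. The cost is
$$O\big(WT\log T\,\log\log n+WT^{3/2}\log^2T\big)=\tilde O(\varepsilon^{-3}\log n).$$

**Lower bound.** Let $\zeta=33\varepsilon\le1/2$ and $J=\lfloor\ln n/(16\zeta)\rfloor$. For each $i\in[J]$, create a group of $2\lceil1/w_i\rceil$ elements of weight $w_i=(1+4\zeta)^{-i}$. Each group has total weight in $[2,4]$. This uses at most $4Jn^{1/4}\le n$ elements, and the rest get weight zero.

For $\sigma\in\{0,1\}^J$, modify each group with $\sigma_i=1$: multiply its first half by $1+\zeta$ and its second half by $1-\zeta$. Normalize to obtain $p_\sigma$. The total weight does not depend on $\sigma$. Since $(1-\zeta)(1+4\zeta)\ge1+\zeta$, all the $p_\sigma$ are sorted in the same order.

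Choose $2^{\Omega(J)}$ strings at pairwise Hamming distance at least $J/4$. Their sorted distributions are at pairwise distance at least $\zeta/16>2\varepsilon$. So a learner identifies $\sigma$ with probability at least $2/3$.

Every conditional probability under $p_\sigma$ is within a factor $1\pm4\zeta$ of its value under the unmodified distribution $p_0$. By the chain rule, a $Q$-query transcript under $p_\sigma$ has relative entropy at most $16Q\zeta^2$ from the transcript under $p_0$. Fano's inequality gives $Q=\Omega(J/\zeta^2)=\Omega(\varepsilon^{-3}\log n)$. ∎

## References

* **[ACK]** J. Acharya, C. Canonne, G. Kamath. A chasm between identity and equivalence testing with conditional queries. *Theory of Computing* 14(19), 2018. arXiv:1411.7346.
* **[AFL]** T. Adar, E. Fischer, A. Levi. Optimal mass estimation in the conditional sampling model. arXiv:2503.12518.
* **[CCK]** D. Chakraborty, S. Chakraborty, G. Kumar. Tight lower bound on equivalence testing in conditional sampling model. SODA 2024. arXiv:2308.11558.
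* **[CFGM]** S. Chakraborty, E. Fischer, Y. Goldhirsh, A. Matsliah. On the power of conditional samples in distribution testing. *SIAM J. Comput.*, 2016. arXiv:1210.8338.
* **[CRS]** C. Canonne, D. Ron, R. Servedio. Testing probability distributions using conditional samples. *SIAM J. Comput.*, 2015. arXiv:1211.2664.
* **[FJOPS]** M. Falahatgar, A. Jafarpour, A. Orlitsky, V. Pichapati, A. T. Suresh. Faster algorithms for testing under conditional sampling. COLT 2015. arXiv:1504.04103.
* **[FRPU]** U. Feige, P. Raghavan, D. Peleg, E. Upfal. Computing with noisy information. *SIAM J. Comput.* 23, 1994.
* **[Gil]** M. Giles. Multilevel Monte Carlo path simulation. *Operations Research* 56, 2008.
* **[JLP]** L. James, A. Lijoi, I. Prünster. Posterior analysis for normalized random measures with independent increments. *Scand. J. Statist.* 36, 2009.
* **[Kam]** G. Kamath. Tight bounds for equivalence testing with non-adaptive conditional samples. arXiv:2610.11145.
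* **[Nar]** S. Narayanan. On distribution testing in the conditional sampling model. arXiv:2007.09895. Conference version in SODA 2021.
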